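# On Approximating Sparsest Cut in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Sparsest Cut with general demands in planar graphs: find a cut minimizing the ratio between its capacity and the demand it separates. Cohen-Addad, Gupta, Klein and Li gave a $(2+\epsilon)$-approximation that runs in quasi-polynomial time $n^{\log^2 n/\mathrm{poly}(\epsilon)}$. We obtain the same factor in randomized polynomial time, for every fixed $\epsilon>0$. Our starting point is the method of Chuzhoy and Ene for independent sets of rectangles, which divides a recursion into phases and discretizes each phase separately. We supply a discretization for planar graphs, and an entropy argument that limits what a sub-instance has to know about the rest of the solution.

## 1 Introduction

In the Sparsest Cut problem we are given a graph with non-negative edge capacities, and a non-negative demand for every pair of vertices. The *sparsity* of a cut is its capacity divided by the total demand it separates, and the task is to find a cut of least sparsity. In general graphs the known approximation factors are roughly $\sqrt{\log n}$ [ALN08].

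The case where the graph is planar and the demands are arbitrary has been studied for decades. It is NP-hard to approximate within any constant below $17/16$ [GTW13]. Rao [Rao99] gave a polynomial-time $O(\sqrt{\log n})$-approximation. Cohen-Addad, Gupta, Klein and Li [CGKL21] reached the factor $2+\epsilon$ with a randomized algorithm of running time $n^{\log^2 n/\mathrm{poly}(\epsilon)}$. A recent preprint [Ope26] shows that planar metrics embed into $\ell_1$ with distortion bounded by a universal constant, which bounds the gap of the metric relaxation by that constant. To our knowledge, whether the factor $2+\epsilon$ can be achieved in polynomial time has remained open. We show that it can.

**Other related work.** For graphs of bounded treewidth, Chlamtáč, Krauthgamer and Raghavendra [CKR10] obtained a constant factor, and Gupta, Talwar and Witmer [GTW13] obtained the factor $2$. Fixed-parameter algorithms appear in [CKM+21, CMV21]. The latter merges levels of a tree decomposition into large bags with small intersections, which resembles our phases. We do not use its analysis. That analysis requires the relaxation and the rounding to give a vertex the same distribution after conditioning on two sibling interfaces, which we cannot ensure here.

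**Our Results and Techniques.** We prove the following theorem.

**Theorem 1.1.** *For every fixed $\epsilon>0$ there is a randomized polynomial-time algorithm that, given a planar instance of Sparsest Cut with general demands, finds a $(2+\epsilon)$-approximate cut with probability at least $1/2$.*

We first recall why the algorithm of [CGKL21] is slow. A cut is a cycle in the dual graph, and the demands are between faces. The cycle is constructed recursively. Once two faces belong to different sub-instances, their sides are chosen independently, which loses a factor of $2$ as in [GTW13]. For this to work, each sub-instance must know all decisions made above it. The running time is therefore exponential in the number of bits decided along a branch of the recursion.

Chuzhoy and Ene [CE16] sped up a quasi-polynomial recursion for rectangles by grouping its levels into *phases*. Only simple sub-instances pass from one phase to the next. Inside a phase, more complex objects are allowed, but they are built from a set of candidates computed for that phase. The size of this set is polynomial in the progress that the phase makes.

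We use the same plan. Each of our phases reduces either the length of a path or the size of a graph by a factor of about $m=\Theta(\sqrt{\log n})$. There are $O(\log n/\log m)$ phases, so each can afford $m^{O(1)}$ recursive calls. It can also enumerate $m^{O(m)}=n^{o(1)}$ objects internally. Two obstacles remain.

The first is that a planar graph has no grid to discretize with. We show that, apart from a part that can be guessed, a near-optimal cycle is a path with bounded detours. We break this path near portals on shortest-path separators, and use random colorings to confine its pieces to disjoint regions. This leaves $m^{O(1)}$ candidates for each piece.

The second is that the pieces interact through the demands. Splitting the path by repeated halving would require telling each piece about $\log m$ splitting points, or $\Theta(\log^2m)$ bits, while we can afford $O(\log m)$. However, two paths that share a splitting point can be recombined there. This destroys all correlation between the two sides except what passes through that point. It therefore suffices to reveal information that is visible at a constant fraction of the splitting points of an interval. Each point holds only $O(\log m)$ bits, so on average a piece receives $O(\log m)$ bits over all scales together. We turn this into an algorithm that discards a $1/m^{O(1)}$ fraction of the remaining ways to split the path, using $m^{O(1)}$ recursive calls.

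Several ingredients come from earlier work.

- Cutting a cycle into simpler cycles and keeping the best one is from [CGKL21]. Our greedy cutting rule is close to those in [Kle06, CGHS25].
- Portals follow [Aro98, Tho04], and the random colorings are a form of color coding [AYZ95].
- Reducing correlation by conditioning, with entropy as the potential, is from [BRS11, RT12]. The condition we enforce is a form of spectral independence [ALO20], and one step in enforcing it adapts the converse mixing lemma of [BL06].
- Our inner loop is the Frank–Wolfe method [FW56].

**Future directions.** The exponent in our running time grows at least exponentially with $1/\epsilon$, and we have not tried to reduce it or to remove the randomness. We do not address factors below $2$.

**Organization.** Section 2 contains preliminaries, and Section 3 states the partitioning theorems. Section 4 describes the recursion and reduces Theorem 1.1 to a statement about one phase. Section 5 develops the tools for removing correlations, and Section 6 uses them to complete the proof. Deferred proofs appear in the Appendix.

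## 2 Preliminaries

We fix $\epsilon$ so that $1/\epsilon\ge100$ is an integer. Constants in asymptotic notation may depend on $\epsilon$. Logarithms are to base $2$, and $\mathrm{Ent}$ denotes entropy.

**Canonical Instances.** We work with a simple connected plane graph $H$ on $n$ vertices, with unit edge lengths and a demand $d(s,t)\ge0$ for every unordered pair of *faces*. Edge sets are added modulo $2$. In such a sum, a walk stands for the edges it uses an odd number of times.

An edge set $X$ is *even* if every vertex has even degree in it. An even set divides the faces into two sides, and $D(X)$ denotes the demand between them. Clearly $D(X+X')\le D(X)+D(X')$. Let $\psi$ be the maximum of $D(X)/|X|$ over non-empty even sets. The instance is *canonical* if $1/2\le\psi\le1$. In that case
$$D(X)\le|X|\quad\text{for every even set }X.\tag{1}$$

**Claim 2.1.** *Given a planar instance of Sparsest Cut, we can efficiently either solve it or compute a list of instances as above, one of which is canonical and has the following property. Any non-empty even set $X$ with $D(X)/|X|\ge\psi/\alpha$ yields a $(1+\epsilon)\alpha$-approximate cut.*

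We run our algorithm on every instance of the list, stopping any run that exceeds the time bound. So we assume that the instance is canonical. We also assume that $n$ is sufficiently large, as otherwise exhaustive search applies.

**Straight Paths.** A path $q_0,\dots,q_r$ is *straight* if $\mathrm{dist}_H(q_i,q_j)\ge\epsilon|i-j|$ for all $i,j$.

**Lemma 2.2.** *We can efficiently compute a list of paths that contains a path $\pi$, with at least one edge, for which the following holds. There is a straight path $Q$ with the same endpoints as $\pi$ and internally disjoint from it, such that $D(\pi+Q)\ge(1-2\epsilon)\psi N$, where $N=|\pi|+|Q|$.*

By trying all possibilities, we assume that $\pi$ and $|Q|$ are known. We fix a face $o$ incident with an edge of $\pi$.

**Separators and Sparse Partitions.** We use two known results.

**Theorem 2.3** ([LT79]). *Given a connected planar graph with non-negative vertex weights and a rooted spanning tree, one can efficiently find two tree paths starting at the root, whose removal leaves components of at most $2/3$ of the total weight each.*

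**Theorem 2.4** (from [BLT14]). *There is a universal constant $c_0\ge1$ such that, for every $\gamma>0$, one can efficiently partition $V(H)$ into parts of diameter at most $c_0\gamma$ in $\mathrm{dist}_H$, so that every ball of radius $\gamma$ meets at most $c_0$ parts.*

The result of [BLT14] is a cover by clusters of diameter $O(\gamma)$, in which every ball of radius $\gamma$ lies in a cluster and every vertex lies in $O(1)$ clusters. Assigning each vertex to a cluster containing its ball gives Theorem 2.4.

**Parameters.** We use the following values.

- $c=(1/\epsilon)^{1/\epsilon}$.
- $m$ is the least power of $c$ that is at least $\sqrt{\log n}$, and $M=c^3m$.
- $\eta=1/\lceil\log n\rceil^2$.
- $K=2^h$ is the least power of two that is at least $50Mm/\eta$.

Note that $K$ and $1/\eta$ are $m^{O(1)}$, and that $m^{O(M)}=n^{o(1)}$.

## 3 Partitions of Sub-Instances

**Sub-Instances.** A *sub-instance* is a tuple $v=(U,A,B,\ell)$. Here $U\subseteq V(H)$, the *terminals* $A$ and $B$ are rooted trees in $H$, the three are vertex-disjoint, and $\ell>0$ is a length bound. We let $\mathrm{size}(v)$ be $\ell$ plus the depths of $A$ and $B$. In set operations, a tree stands for its vertex set.

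A *route* of $v$ is a path $R$ from $A$ to $B$ whose inner vertices lie in $U$. We write $\hat R$ for $R$ extended along the two trees to their roots.

A sub-instance is *basic* if $\ell<2$ or $U=\emptyset$. Otherwise it is *splitting* if $H[U]$ is connected, and *branching* if it is not. For the rest of this section we fix a splitting sub-instance $v$, and set
$$\tau=\ell/K,\qquad r_0=\epsilon\tau/(8c_0).$$

**Sweeps.** The next theorem orders all vertices so that an unknown straight path is traversed almost in order, and the initial segments of the order have short descriptions. A *range* is an interval $[a,b]\subseteq[-\ell,2\ell]$ whose endpoints are multiples of $\tau$.

**Theorem 3.1.** *There are a constant $c_1$ and an efficient randomized algorithm that assigns a set $\Lambda(\kappa)\subseteq V(H)$ to every binary string $\kappa$ of length at most $c_1\log m$, called a program. For every fixed straight path $q_0,\dots,q_r$ with $r\le\ell$, with probability at least $1-n^{-3}$ there is a function $\varphi:V(H)\to\mathbb R$ with the following properties.*

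1. *If $\mathrm{dist}_H(u,q_i)\le r_0$, then $|\varphi(u)-i|\le\tau$.*
2. *One can assign a program $\kappa(Y_1,\dots,Y_g)$ to every sequence of ranges $Y_1\supseteq\dots\supseteq Y_g=[a,b]$ with $1\le g\le\log M$, so that extending the sequence extends the program, and*
$$\{\varphi<a\}\subseteq\Lambda(\kappa(Y_1,\dots,Y_g))\subseteq\{\varphi<b\}.$$

Taking $a=b$ shows that the set $\{\varphi<a\}$ itself has a program.

**Portals.** Let $U^\circ$ be the set of vertices of $U$ within distance $\ell$ of $A$ in $H[U\cup A]$. Contract $A$ in $H[U^\circ\cup A]$, and take a breadth-first tree rooted at the contracted vertex. Apply Theorem 2.3 repeatedly, each time placing unit weights on a remaining component with more than $|U|/m$ vertices.

This gives a set $\Sigma\subseteq U^\circ$ such that every component of $H[U^\circ\setminus\Sigma]$ has at most $|U|/m$ vertices. The set $\Sigma$ is a union of $O(m\log m)$ paths of $H[U]$, each with at most $\ell$ vertices. We choose $m^{O(1)}$ *portals* on these paths, so that every vertex of $\Sigma$ is within distance $r_0$ of a portal in $H[U]$.

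**Separations and Rules.** A *separation* is a triple $x=(L,T,z)$. The *initial* separation is $(\emptyset,A,0)$, and the *final* one is $(U,B,\ell)$. An *inner* separation is specified by a multiple $z\in[0,\ell]$ of $\tau$, three programs $\kappa^-,\kappa,\kappa^+$, and a portal in the set $W=(U\cap\Lambda(\kappa^+))\setminus\Lambda(\kappa^-)$. Its tree $T$ is a breadth-first tree of $H[W]$, grown from the portal up to distance $24m\tau$, and $L=(U\cap\Lambda(\kappa))\setminus T$. There are $m^{O(1)}$ separations.

Let $x=(L,T,z)$ be non-final and $x'=(L',T',z')$ be non-initial. The pair $(x,x')$ is a *piece* if $L\cup(T\cap U)\subseteq L'$ and $z\le z'$. We view it as the sub-instance $(U',T,T',\ell')$, where
$$\ell'=\min\{\ell,\,z'-z+\tau\},\qquad
U'=\begin{cases}L'\setminus(L\cup T)&\text{if }\ell'\le2\ell/m,\\ (L'\cap U^\circ)\setminus(L\cup T\cup\Sigma)&\text{otherwise.}\end{cases}$$

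A *rule* is a sequence $x^0,\dots,x^k$ with $k\le M$, leading from the initial to the final separation, in which consecutive separations form pieces. The vertex sets of its pieces and its inner trees are pairwise disjoint subsets of $U$. Hence routes $R_1,\dots,R_k$ of the pieces can be joined through the trees into a route $R$ of $v$, and $\hat R=\sum_p\hat R_p$. By the choice of $K$, the pieces $w_1,\dots,w_k$ satisfy
$$\sum_p\mathrm{size}(w_p)\le\mathrm{size}(v)+49Mm\tau\le(1+\eta)\,\mathrm{size}(v).\tag{2}$$

**Theorem 3.2.** *Let $R$ be a straight route of $v$ with $2\le|R|\le\ell$, for which Theorem 3.1 provides a function $\varphi$. Then there is a rule $x^0,\dots,x^k$, with $x^p=(L_p,T_p,z_p)$ and $k\le2m+1$, such that:*

1. *the pieces have routes $R_1,\dots,R_k$ that are edge-disjoint subpaths of $R$ and respect the length bounds of the pieces;*
2. *$\hat R+\sum_p\hat R_p$ is an even set with at most $\eta\ell$ edges; and*
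3. *there are multiples $a_1\le\dots\le a_k$ of $\tau$ in $[-\ell,2\ell]$ such that $U\cap\{\varphi<a_p\}$ is contained in $L_p$ and, for $p>1$, contains $L_{p-1}\cup T_{p-1}$.*

## 4 Algorithm Outline

**The Tree of Sub-Instances.** The root has $U=V(H)\setminus V(\pi)$, the two endpoints of $\pi$ as its terminals, and $\ell=|Q|$. The children of a splitting node are its pieces, computed with fresh randomness. A branching node has one child for each component of $H[U]$, with the same terminals and length bound. Basic nodes are leaves.

Between consecutive splitting nodes on a branch, either $\ell$ drops by a factor of $m/2$ or $|U|$ drops by a factor of $m$, and neither grows. So a branch has at most $\Gamma=O(\log n/\log m)$ splitting nodes. Let *layer $j$* consist of the splitting nodes with exactly $j$ splitting proper ancestors. The sum of $|U|$ over layer $j$ is at most $n\cdot m^{O(j)}$, so the tree has polynomial size. Note also that $\eta\Gamma=o(1)$.

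The *solutions* of a node are the routes obtained as follows.

- If $\ell\ge1$, every edge between $A$ and $B$ is a solution.
- At a branching node, every solution of a child is a solution.
- At a splitting node, joining solutions of the pieces of a rule gives a solution.

By (2), every solution $R$ of $v$ satisfies
$$|\hat R|\le(1+\eta)^\Gamma\mathrm{size}(v)\le(1+\epsilon)\,\mathrm{size}(v).\tag{3}$$
We delete all nodes that cannot be used in forming a solution of the root, together with the rules containing them. For every remaining node $v$ we fix an arbitrary solution $R^0_v$.

**The Reference Solution.** For the analysis, we pass $Q$ down the tree. If the current route is a single edge, we stop. At a branching node we move to the component containing its inner vertices, and at a splitting node we apply Theorem 3.2. This uses Theorem 3.1 at most $n\Gamma\le n^2$ times, each time for a path that is independent of the randomness at that node. All uses succeed with probability at least $1-1/n$, and we assume that they do.

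We call the visited nodes *reference nodes*. Joining the final edges back together gives a solution $R^*_v$ of each reference node $v$, and in particular a solution $R^*$ of the root. By (2), the reference nodes in one layer have total size at most $2N$. Theorem 3.2 and (1) now give
$$D(\pi+R^*)\ge D(\pi+Q)-2\eta\Gamma N\ge(1-3\epsilon)\psi N.\tag{4}$$

**Assigning the Faces.** A solution $R$ of the root gives each face $s$ a label $\sigma_s$. The label is $-1$ if $\pi+R$ separates $s$ from $o$, and $+1$ otherwise. We now define the set $F(v)$ of faces whose labels are decided at node $v$. At the root it contains all faces, and the children of a branching node inherit its set.

Let $v$ be a splitting node, let $L\subseteq U$, and let $T$ be a possibly empty tree in $H[U\setminus L]$. Let $Z$ be the vertex set of the component of $H[(U\setminus(L\cup T))\cup B]$ that contains $B$. Let $H(L,T)$ consist of $H[Z]$, the tree $T$, and all edges between $Z$ and $T$. Define
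$$F(L,T)=\{s\in F(v):\text{ some cycle of }H(L,T)\text{ separates }s\text{ from }o\}.$$
For an inner separation $x=(L,T,z)$, put $F(x)=F(L,T)$. For the initial separation put $F(x)=F(v)$, and for the final one put $F(x)=\emptyset$. A piece $w=(x,x')$ receives $F(w)=F(x)\setminus F(x')$.

**Lemma 4.1.**

1. *If $L\cup T\subseteq L'$, then $F(L',T')\subseteq F(L,T)$. Hence the sets $F(w)$ of the pieces of a rule partition $F(v)$.*
2. *If a solution of the root is formed using a solution $R$ of a node $w$, then the label of each $s\in F(w)$ depends only on $w$ and $R$.*

We denote this label by $\sigma_s(R)$. Let $D_w(R)$ be the total demand of the pairs within $F(w)$ that receive different labels.

**Observation 4.2.** *Let $R,R'$ be solutions of $w$, and let $W=\{s\in F(w):\sigma_s(R)\ne\sigma_s(R')\}$. The demand between $W$ and all other faces of $H$ is at most $4\,\mathrm{size}(w)$.*

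**Proof.** Replace $R$ by $R'$ in a solution of the root. By Lemma 4.1, no label outside $F(w)$ changes, so $W$ is a side of the even set $\hat R+\hat R'$. Now apply (1) and (3). ∎

Put $S_v=\mathrm{size}(v)+D_v(R_v^0)$. By Observation 4.2, every solution $R$ of $v$ satisfies $D_v(R)\le4S_v$ and $S_v\le5\,\mathrm{size}(v)+D_v(R)$.

**Queries.** A node learns about the rest of the solution through a linear objective. A *query* to $v$ is a vector $y\in\mathbb Q^{F(v)}$ with $|y_s|\le\sum_{t\notin F(v)}d(s,t)$ for all $s$. Define
$$\mathrm{val}_y(R)=2D_v(R)+\langle y,\sigma(R)\rangle.$$
By Observation 4.2, the second term varies by at most $8\,\mathrm{size}(v)$ over all solutions.

For a reference node $v$, let $\mathrm{err}(v)=3\eta\sum_uS_u$, where $u$ ranges over the splitting reference nodes in the subtree of $v$.

**Theorem 4.3.** *There is a recursive procedure that, given a node $v$ and a query $y$, returns a solution $R$ of $v$. It makes $m^{O(1)}$ calls to children if $v$ is splitting, makes one call per child if $v$ is branching, and takes polynomial time apart from these calls. If $v$ is a reference node, then*
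$$\mathrm{val}_y(R)\ge(1-9\epsilon)D_v(R_v^*)+\langle y,\sigma(R_v^*)\rangle-\mathrm{err}(v).\tag{5}$$

**Proof of Theorem 1.1.** Call the procedure at the root with $y=0$. The argument that bounds the size of the tree also shows that the total number of calls is polynomial.

The reference nodes in one layer have disjoint sets $F(u)$. Their values $S_u$ therefore sum to at most $10N+D(\pi+R^*)\le12N$, and the error at the root is at most $36\eta\Gamma N\le\epsilon\psi N$. By (3), (4) and (5), the returned solution $R$ satisfies
$$2D(\pi+R)\ge(1-13\epsilon)\psi N,\qquad|\pi+R|\le(1+\epsilon)N.$$
Claim 2.1 gives the factor $2(1+\epsilon)^2/(1-13\epsilon)$, and we rescale $\epsilon$. ∎

## 5 Removing Correlations

In this section $\mathcal W$ is any finite set with the uniform distribution, and $x_1,\dots,x_M$ are functions on it. Norms are those of $L^2(\mathcal W)$. We view a partition of $\mathcal W$ as the random variable that names the cell.

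Divide $[M]=\{1,\dots,M\}$ into $c$ equal intervals, and continue recursively down to singletons. The resulting intervals, including $[M]$, are called *blocks*. The parent of a block $J$ is denoted by $J^+$.

**Definition.** A partition $\mathcal H$ of $\mathcal W$ is *mixing* for a block $I$ if, for every cell $C$ and every $f:C\to\mathbb R$,
$$\frac1{|I|}\sum_{k\in I}\mathrm{Var}_C\big(\mathbf E_C[f\mid x_k]\big)\le c^{-2}\,\mathrm{Var}_C(f).$$

The first lemma makes a partition mixing, and pays for the added entropy with information about the $x_k$.

**Lemma 5.1.** *Given a partition $\mathcal H'$ and a block $I$, we can compute, in time polynomial in $|\mathcal W|$ and $M$, a refinement $\mathcal H$ that is mixing for $I$ and satisfies*
$$\mathrm{Ent}(\mathcal H\mid\mathcal H')\le\frac{O(1)}{|I|}\sum_{k\in I}\big(\mathrm{Ent}(x_k\mid\mathcal H')-\mathrm{Ent}(x_k\mid\mathcal H)\big).$$

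**The Resampling Process.** Suppose that every non-singleton block $I$ has a partition $\mathcal H_I$ that is mixing for $I$ and refines the partition of its parent. Write $E_If=\mathbf E[f\mid\mathcal H_I]$.

For every block $J\ne[M]$, choose a *break point* $k_J\in J$ uniformly and independently. Start with a uniform element $\omega\in\mathcal W$. For $i=1,\dots,M$, perform two steps.

1. Record the current element as $\omega^i$.
2. For each $J$ with $k_J=i$, from smallest to largest, replace the current element by a uniform one with the same cell of $\mathcal H_{J^+}$ and the same value of $x_i$.

For any fixed break points, every $\omega^i$ is uniform, and $x_i(\omega^i)=x_i(\omega^{i+1})$.

The transition operator of the step for $J$ is the orthogonal projection $\Pi_Jf=\mathbf E[f\mid\mathcal H_{J^+},x_{k_J}]$. Let $\mathcal T_J$ be the operator that applies the projections $\Pi_{J'}$ of all blocks $J'\subseteq J$, in the order of the process.

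**Lemma 5.2.** *For every block $J\ne[M]$ and every fixed $f$ with $E_{J^+}f=0$, we have $\mathbf E\|\mathcal T_Jf\|^2\le\epsilon^2\|f\|^2$, where the expectation is over the break points.*

**Proof.** The partition $\mathcal H_{J^+}$ is mixing and $|J^+|=c|J|$. So every fixed $g$ with $E_{J^+}g=0$ satisfies $\mathbf E\|\Pi_Jg\|^2\le\|g\|^2/c$. This proves the lemma for singletons, and we continue by induction.

Let $J_1,\dots,J_c$ be the children of $J$, assume $\|f\|=1$, and write $f=g+e$ with $g=E_Jf$. All projections applied before $\Pi_J$ fix $g$, and all projections are contractions. Hence $\mathbf E\|\mathcal T_Jg\|^2\le1/c$.

If $k_J\in J_p$, then $\|\mathcal T_Je\|\le\|\mathcal T_{J_{p-1}}\cdots\mathcal T_{J_1}e\|$. The operators $\mathcal T_{J_1},\dots,\mathcal T_{J_c}$ are independent of each other and of $k_J$, and each preserves the condition $E_Je=0$. By induction,
$$\mathbf E\|\mathcal T_Je\|^2\le\frac1c\sum_{p\ge1}\epsilon^{2(p-1)}\le\frac2c.$$
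Altogether, $\mathbf E\|\mathcal T_Jf\|^2\le6/c\le\epsilon^2$. ∎

## 6 A Phase with $m^{O(1)}$ Recursive Calls

We now prove Theorem 4.3. The procedure always considers $R_v^0$ and all single-edge solutions of $v$, and returns the best solution it has considered. At a branching node it also passes $y$ to every child. By induction, this gives (5) except when $v$ is a splitting node whose reference solution uses a rule. From now on we fix a splitting node $v$ and a query $y$.

### 6.1 Words

A *name* is a string of one of two forms. It is either a program $\kappa$, with associated face set $F(U\cap\Lambda(\kappa),\emptyset)$, or a program followed by the symbol $\#$ and the binary index of a separation $x$, with associated face set $F(x)$. Names have length $O(\log m)$.

**Definition.** A *word* consists of the following.

- A sequence $x_0,\dots,x_M$ of separations that becomes a rule when consecutive repetitions are removed.
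- A name $\kappa_J$ for every block $J\ne[M]$, having $\kappa_{J^+}$ as a prefix. Here $\kappa_{[M]}$ is empty. If $J=\{i,\dots,i'\}$, the face set $\Phi_J$ of $\kappa_J$ must satisfy $F(x_{i'})\subseteq\Phi_J\subseteq F(x_{i-1})$.

If $x_{i-1}\ne x_i$, we say that the piece $(x_{i-1},x_i)$ and its faces have *position* $i$. Thus $\Phi_J$ contains every face positioned to the right of $J$, and no face positioned to its left. There are $m^{O(M)}=n^{o(1)}$ words.

Given a non-empty set $\mathcal W$ of words, we construct the partitions $\mathcal H_I$ from the top down. We refine $\mathcal H_{I^+}$ (the trivial partition if $I=[M]$) by the names of the children of $I$, and then apply Lemma 5.1.

**Claim 6.1.** $\sum_{i=1}^M\mathrm{Ent}(\mathcal H_{\{i\}^+})=O(M\log m)$.

**Proof.** By the chain rule, the sum equals $\sum_I|I|\,\mathrm{Ent}(\mathcal H_I\mid\mathcal H_{I^+})$, taken over the non-singleton blocks.

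Given $\kappa_{J^+}$, the name $\kappa_J$ can be encoded with $2(|\kappa_J|-|\kappa_{J^+}|+1)$ bits. These lengths telescope along the blocks containing a position. So the names contribute at most
$$2c\sum_{i=1}^M\big(\mathbf E|\kappa_{\{i\}}|+\log M\big)=O(M\log m).$$
The applications of Lemma 5.1 contribute at most
$$O(1)\sum_I\sum_{k\in I}\big(\mathrm{Ent}(x_k\mid\mathcal H_{I^+})-\mathrm{Ent}(x_k\mid\mathcal H_I)\big)\le O(1)\sum_k\mathrm{Ent}(x_k)=O(M\log m).\qquad∎$$

A cell is *heavy* if its probability is at least $m^{-c_2}$, and *light* otherwise. Let $\mathrm{light}(\omega)$ count the positions $i$ for which the cell of $\omega$ in $\mathcal H_{\{i\}^+}$ is light. By Claim 6.1 and Markov's inequality, we can fix the constant $c_2$, independently of $\mathcal W$, so that
$$\mathbf E[\mathrm{light}(\omega)]\le\epsilon m.\tag{6}$$

**Definition.** Let $C$ be a heavy cell of $\mathcal H_I$, and let $J_1,\dots,J_c$ be the children of $I$. We say that $C$ *splits* a pair $\{s,t\}\subseteq F(v)$ if, possibly after exchanging $s$ and $t$, there are indices $1<p<q<c$ with $4\le q-p\le\epsilon c$ such that the following holds. In every word of $C$, the position of $s$ lies in $J_{p-1}\cup J_p\cup J_{p+1}$, and the position of $t$ lies in $J_{q-1}\cup J_q\cup J_{q+1}$.

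In this case $I$ is the smallest block containing both positions. So among the cells containing a given word, at most one splits a given pair.

Suppose that $v$ is a reference node. Let $\Delta^*$ be the demand that $R_v^*$ separates between faces of different pieces of its rule.

**Lemma 6.2.** *There is a word $\omega^*$ for the rule of $R_v^*$ with the following property. For every $\mathcal W$ containing $\omega^*$, the pairs that are separated by $R_v^*$ and split by a cell containing $\omega^*$ have total demand at least*
$$\big(1-4\epsilon-\mathrm{light}(\omega^*)/m\big)\Delta^*.$$

**Proof.** *Positions.* Let $\Delta_p$ be the part of $\Delta^*$ between piece $p$ and later pieces. Set $i_1=1$ and $i_{p+1}=i_p+1+\lfloor m\Delta_p/\Delta^*\rfloor$, reading $0/0$ as $0$. All these numbers are at most $3m+1$. Place piece $p$ at position $b+\epsilon^{-g}i_p\le M$, where $g\in\{0,\dots,1/\epsilon-1\}$ and $b\in\{0,\dots,c^2m-1\}$ are uniform and independent. By the spacing, the part of $\Delta^*$ with both faces positioned in a block $I$ is always at most $\Delta^*|I|/m$.

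Consider two pieces, at positions $i<i'$. With probability $1-2\epsilon$ over $g$, there is an integer $l\ge0$ with $c^l/\epsilon\le i'-i<\epsilon c^{l+1}$. In that case $c^{l+1}$ divides $c^2m$. So with probability at least $1-2\epsilon$ over $b$, the interval $[i-c^l,i'+c^l]$ lies in one block $I$ of length $c^{l+1}$. If both events occur, call the two pieces *well placed*. They then lie in children $J_p,J_q$ of $I$ with $1<p<q<c$ and $4\le q-p\le\epsilon c$. Fix $g$ and $b$ so that well-placed pairs carry at least $(1-4\epsilon)\Delta^*$.

*Names.* A block $J\ne[M]$ containing exactly the pieces $p,\dots,p'$ receives the range $[a_p,a_{p'}]$ from Theorem 3.2. Its name is the program that Theorem 3.1 assigns to the ranges of the blocks leading down to $J$. The condition on $\Phi_J$ follows from Theorem 3.2(3) and Lemma 4.1(1).

A maximal block containing no piece has only one separation. Its name is the name of its parent, followed by $\#$ and the index of that separation. Its sub-blocks repeat this name. This defines $\omega^*$.

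*Split pairs.* Take faces $s,t$ of two well-placed pieces, with $I,p,q$ as above. We have $s\in\Phi_{J_{p-1}}\setminus\Phi_{J_{p+1}}$. These two sets are the same for all words in the cell $C\in\mathcal H_I$ of $\omega^*$. So in all these words $s$ is positioned in $J_{p-1}\cup J_p\cup J_{p+1}$, and similarly for $t$. Thus $C$ splits $\{s,t\}$ unless it is light.

The maximal blocks in which the cell of $\omega^*$ is light have total length at most $\mathrm{light}(\omega^*)$. They therefore contain at most $\Delta^*\mathrm{light}(\omega^*)/m$ of the demand. ∎

### 6.2 Policies

The *context* of a piece in a word $\omega$ consists of the piece, its position $i$, and the heavy cells containing $\omega$ in the partitions $\mathcal H_I$ with $i\in I$. This list of cells is determined by its member with the smallest block. Hence there are only $m^{O(1)}$ contexts.

A *policy* $P$ assigns to every context a distribution over solutions of its piece. Draw a uniform word $\omega\in\mathcal W$, and for each of its pieces independently draw a solution $R_i$ according to its context. For a cell $C$ that splits $\{s,t\}$, put
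$$\theta_{C,s,t}=\mathbf E\big[(\sigma_s+\sigma_t)/2\ \big|\ \omega\in C\big].$$
With $\rho=1-4\epsilon$, and with $y$ restricted to the faces of each piece, define
$$G(P)=\mathbf E\sum_i\mathrm{val}_y(R_i)+\rho\sum_{C\text{ splits }\{s,t\}}\Pr[C]\,d(s,t)\,(1-\theta_{C,s,t}^2).$$

**Lemma 6.3.** *Some solution $R$ of $v$, formed from a rule and from solutions in the support of $P$, has $\mathrm{val}_y(R)\ge G(P)$.*

**Proof.** Run the resampling process. At position $i$, take the piece of $\omega^i$, if there is one, and draw its solution according to its context in $\omega^i$. Consecutive words agree on their common separation, so these pieces form a rule. We obtain a random solution $R$ of $v$, with
$$\mathrm{val}_y(R)=\sum_i\mathrm{val}_y(R_i)+\sum_{\{s,t\}\text{ in different pieces}}d(s,t)(1-\sigma_s\sigma_t).$$
Each $\omega^i$ is uniform, so the expectation of the first sum is the first term of $G(P)$. The terms of the second sum are non-negative.

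Let $C\in\mathcal H_I$ split $\{s,t\}$, with indices $p,q$. Put $Y=J_{p-1}\cup\dots\cup J_{q+1}$, so that $|Y|\le2\epsilon|I|$. Let $\mathcal E_C$ be the event that neither $I$ nor any of its ancestors has its break point in $Y$, and that the word recorded at the first position of $Y$ lies in $C$. Then $\Pr[\mathcal E_C]\ge(1-3\epsilon)\Pr[C]$.

Given $\mathcal E_C$ and all break points, every word recorded in $Y$ is uniform on $C$. In particular, the separations at the two ends of $J_{p-1}\cup J_p\cup J_{p+1}$ come from words of $C$. So $R$ also positions $s$ in this interval, and likewise for $t$. It follows that, for a fixed pair, the events $\mathcal E_C$ are disjoint: the two positions determine $I$, and the word recorded at the position of $s$ determines $C$.

Condition on $\mathcal E_C$, and fix all break points except those of $J=J_{p+2}$ and its sub-blocks. Let $\alpha$ and $\beta$ be the means of $\sigma_s$ and $\sigma_t$. Summing over the possible positions of each face shows that $(\alpha+\beta)/2=\theta$, where $\theta=\theta_{C,s,t}$.

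Let $f$ be the mean of $\sigma_s$ given the word on entering $J$, and let $g$ be the mean of $\sigma_t$ given the word on leaving $J$. These are functions on $C$ with values in $[-1,1]$, and they do not depend on the remaining break points. By the Markov property,
$$\mathbf E[\sigma_s\sigma_t]=\alpha\beta+\mathbf E\,\langle\mathcal T_J(f-\alpha),\,g-\beta\rangle_C .$$
Apply Cauchy–Schwarz, and Lemma 5.2 to $f-\alpha$ extended by zero outside $C$. This gives
$$\mathbf E[\sigma_s\sigma_t]\le\alpha\beta+\epsilon\sqrt{(1-\alpha^2)(1-\beta^2)}\le\theta^2+\epsilon(1-\theta^2).$$
So the event $\mathcal E_C$ contributes at least $(1-3\epsilon)(1-\epsilon)\Pr[C]\,d(s,t)(1-\theta^2)$ to the expectation of the second sum. Hence $\mathbf E[\mathrm{val}_y(R)]\ge G(P)$. ∎

### 6.3 The Algorithm

**Improving a Policy.** Given $P$, we make one recursive call for each context. If $w$ is its piece, the query is
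$$y'_s=y_s-\rho\sum_{C}\ \sum_{t:\ C\text{ splits }\{s,t\}}d(s,t)\,\theta_{C,s,t}\qquad(s\in F(w)),$$
where $C$ ranges over the cells of the context. Each $t$ occurs at most once and lies in $F(v)\setminus F(w)$, so $y'$ is a query to $w$.

Let $P'$ be the deterministic policy formed by the answers. For a word $\omega$, let $R'_i$ be the answers for its contexts and $\sigma'$ the resulting labels. Define
$$u(\omega)=\sum_i\mathrm{val}_y(R_i')+\rho\sum_{\substack{C\ni\omega\\ C\text{ splits }\{s,t\}}}d(s,t)\Big(1+\theta_{C,s,t}^2-\theta_{C,s,t}(\sigma'_s+\sigma'_t)\Big).\tag{7}$$
For any real $\theta$ and any labels $\sigma_s,\sigma_t\in\{\pm1\}$,
$$1+\theta^2-\theta(\sigma_s+\sigma_t)\ge\mathbf 1[\sigma_s\ne\sigma_t].\tag{8}$$

**The Main Loop.** Write $S=S_v$, and let $\mathrm{best}$ be the largest value $\mathrm{val}_y$ of a solution considered so far. For every multiple $\Delta$ of $\eta S$ in $[0,5S]$, we let $\mathcal W$ be the set of all words, and repeat the following round until $\mathcal W$ is empty.

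1. Compute the partitions $\mathcal H_I$ for $\mathcal W$. Let $P$ be the policy that always chooses the solutions $R^0_w$.
2. Compute $P'$ and $u$. If $\mathbf E[u]>G(P)+\eta S$, replace $P$ by $(1-\frac\eta{32})P+\frac\eta{32}P'$ and repeat this step.
3. Consider every solution formed from a rule and from solutions in the support of $P$, and update $\mathrm{best}$.
4. Delete from $\mathcal W$ every word $\omega$ with
$$u(\omega)+\Delta\cdot\mathrm{light}(\omega)/m\le\mathrm{best}+\epsilon\Delta+2\eta S.\tag{9}$$

### 6.4 Analysis

**Claim 6.4.** *Step 2 is executed $O(1/\eta^2)$ times in each round.*

**Proof.** Run any two policies on the same word, and let $\chi_s$ indicate that they label $s$ differently. By Observation 4.2 and (2),
$$\sum_{\{s,t\}\text{ in different pieces}}d(s,t)(\chi_s+\chi_t)\le8S.$$
If $\theta$ and $\theta'$ are the values of $\theta_{C,s,t}$ under the two policies, then $|\theta-\theta'|\le\mathbf E[\chi_s+\chi_t\mid C]$. Therefore
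$$\sum_{C\text{ splits }\{s,t\}}\Pr[C]\,d(s,t)\,|\theta-\theta'|\le8S.\tag{10}$$
Together with Observation 4.2, this shows that $G$ varies by $O(S)$ over all policies.

Now take the policies $P$ and $P'$. Expanding the squares gives, for $0\le\gamma\le1$,
$$G\big((1-\gamma)P+\gamma P'\big)=(1-\gamma)G(P)+\gamma\,\mathbf E[u]-\gamma^2\rho\sum\Pr[C]\,d(s,t)(\theta-\theta')^2.$$
By (10), the last sum is at most $16S$. With $\gamma=\eta/32$, each replacement in Step 2 increases $G$ by at least $\eta^2S/64$. ∎

**Claim 6.5.** *Each round deletes at least an $\eta/19$ fraction of $\mathcal W$.*

**Proof.** After Step 3, Lemma 6.3 gives $\mathbf E[u]\le\mathrm{best}+\eta S$. By (7) and (8), every word has $u(\omega)\ge\langle y,\sigma'\rangle$. As $\sigma'$ is the labeling of a solution of $v$, the bounds of Section 4 show that this is at least $\mathrm{best}-16S$.

So the random variable $u(\omega)+\Delta\,\mathrm{light}(\omega)/m-\mathrm{best}+16S$ is non-negative. By (6), its mean is at most $\mu=16S+\eta S+\epsilon\Delta\le18S$. A word survives only if the variable exceeds $\mu+\eta S$. By Markov's inequality, this has probability at most $1-\eta/19$. ∎

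**Running Time.** There are $O(1/\eta)$ values of $\Delta$, and $O(M\log m/\eta)$ rounds for each. Every execution of Step 2 makes $m^{O(1)}$ recursive calls. The total number of calls is therefore $m^{O(1)}$.

Step 3 examines $m^{O(M)}=n^{o(1)}$ solutions, and all other work is polynomial in the input size and the number of words. The numbers $\theta_{C,s,t}$ are rationals with $m^{O(1)}$ bits, so the queries keep polynomial bit length throughout the recursion.

**The Value of the Solution.** Let $v$ be a reference node, and let $w_1,\dots,w_k$ be the pieces of its reference rule. Since $\Delta^*\le4S$, one of the runs has $\Delta^*\le\Delta\le\Delta^*+\eta S$. Consider the round of that run in which $\omega^*$ is deleted, and let $y^p$ be the last query made for the context of $w_p$ in $\omega^*$.

By the definition of the queries, (7) can be rewritten as
$$u(\omega^*)=\sum_p\mathrm{val}_{y^p}(R'_p)+\rho\sum_{\substack{C\ni\omega^*\\ C\text{ splits }\{s,t\}}}d(s,t)(1+\theta_{C,s,t}^2).$$
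Apply (5) inductively to each $w_p$, and expand the queries again. With $\sigma^*=\sigma(R_v^*)$, we obtain
$$\begin{aligned}u(\omega^*)\ \ge\ &(1-9\epsilon)\sum_pD_{w_p}(R^*_{w_p})+\langle y,\sigma^*\rangle-\sum_p\mathrm{err}(w_p)\\&+\rho\sum_{\substack{C\ni\omega^*\\ C\text{ splits }\{s,t\}}}d(s,t)\Big(1+\theta_{C,s,t}^2-\theta_{C,s,t}(\sigma_s^*+\sigma_t^*)\Big).\end{aligned}$$
By (8) and Lemma 6.2, the last term is at least $(1-8\epsilon)\Delta^*-\Delta\,\mathrm{light}(\omega^*)/m$. Substituting into (9) gives
$$\mathrm{best}\ge(1-9\epsilon)\Big(\sum_pD_{w_p}(R^*_{w_p})+\Delta^*\Big)+\langle y,\sigma^*\rangle-\sum_p\mathrm{err}(w_p)-3\eta S.$$
The expression in parentheses equals $D_v(R^*_v)$, so this is (5). This completes the proof of Theorem 4.3, and with it the proof of Theorem 1.1. ∎

# Appendix

## A Proofs Omitted from Section 2

### A.1 Proof of Claim 2.1

If a cut of capacity zero separates positive demand, we return it. Otherwise, we make the graph connected by adding edges of capacity zero, keeping it planar. Let $E$ be its edge set.

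Guess the largest capacity $w$ of an edge in an optimal cut, and put $u=\epsilon w/|E|$. Contract all edges of capacity greater than $w$, merging demands and deleting loops. Replace each remaining edge, of capacity $a$, by $3(1+\lfloor a/u\rfloor)$ parallel edges of capacity $u/3$. No remaining cut becomes cheaper. The optimal cut survives, and its capacity grows by at most $\epsilon w$, hence by a factor of at most $1+\epsilon$.

Let $H$ be the dual graph. It is simple, since every dual edge has been subdivided into at least three edges. Its even sets correspond exactly to the cuts. Finally, $\psi$ lies between $\max d(s,t)/|E(H)|$ and $\sum d(s,t)$. So one of $O(\log n)$ scalings of the demands by a power of two is canonical. ∎

### A.2 Proof of Lemma 2.2

Fix a shortest path between every ordered pair of vertices. The list consists of all paths obtained by extending one of these, possibly of length zero, by one edge.

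By subadditivity, some cycle $X$ has $D(X)=\psi|X|$. View it as a walk from a vertex to itself. Call a subwalk *loose* if it has positive length and the distance between its ends is at most $\epsilon$ times its length. As long as the walk has positive length, it is itself loose. Choose a minimal loose subwalk $Q_i$, replace it by the fixed shortest path $\pi_i$ between its ends, and repeat.

At the end, $X=\sum_i(Q_i+\pi_i)$ and $|X|=\sum_i(|Q_i|-|\pi_i|)$. Since $|\pi_i|\le\epsilon|Q_i|$, we get $\sum_i(|Q_i|+|\pi_i|)\le\frac{1+\epsilon}{1-\epsilon}|X|$. Hence some $i$ satisfies
$$D(Q_i+\pi_i)\ge(1-2\epsilon)\psi\,(|Q_i|+|\pi_i|).$$

By minimality, every proper subwalk of $Q_i$ is a straight path. No inner vertex of $Q_i$ lies on $\pi_i$, since it would divide $Q_i$ into two subwalks, one of them loose. Also $|Q_i|\ge2$. Moving the first edge of $Q_i$ to $\pi_i$ gives the paths $Q$ and $\pi$. ∎

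## B Proofs Omitted from Section 3

### B.1 Proof of Theorem 3.1

For $0\le j\le h$, let $\lambda_j=\ell2^{-j}$, so that $\lambda_h=\tau$. Let $\mathcal P_j$ be the partition from Theorem 2.4 for $\gamma_j=\epsilon\lambda_j/(4c_0)$. Note that $r_0\le\gamma_j/2$.

**Tables and programs.** A *slot* is a pair $(j,z)$, where $z$ is a multiple of $\lambda_j$. For each slot with $j<h$, independently draw an infinite sequence of independent uniform maps $\mathcal P_{j+1}\to\{-2,\dots,2\}$. A map is generated only when needed, and we view it as a function on vertices.

A *table* selects one map $\chi_{j,z}$ from each sequence. It defines functions
$$\varphi_0(u)=0,\qquad\varphi_{j+1}(u)=\varphi_j(u)+\lambda_{j+1}\,\chi_{j,\varphi_j(u)}(u).$$
For every table,
$$|\varphi_{j'}(u)-\varphi_j(u)|\le2\lambda_j\quad\text{whenever }j'\ge j.\tag{11}$$

A program controls a pointer that starts at $(0,0)$. An instruction of $O(1)$ bits moves it from $(j,z)$ to $(j,z\pm\lambda_j)$ or to $(j+1,z)$. An instruction of $O(1+\log\nu)$ bits selects the $\nu$-th map at the current slot. Slots with no selection use their first map. If the pointer ends at $(j,z)$, the output is $\Lambda=\{\varphi_j<z\}$. Malformed programs output the empty set.

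**The correct table.** Say that $u$ is *near* $i$ if $\mathrm{dist}_H(u,q_i)\le r_0$. For a slot $(j,z)$, call a part of $\mathcal P_{j+1}$ *relevant* if it contains a vertex near some $i$ with $|i-z|\le\lambda_j$. All such vertices are covered by $O(1)$ balls of radius $\gamma_{j+1}$, so only $O(1)$ parts are relevant.

For each relevant part, fix one such index $i_0$, and a digit $\chi\in\{-2,\dots,2\}$ with $|z+\lambda_{j+1}\chi-i_0|\le\lambda_{j+1}/2$. Let $\nu_{j,z}$ be the index of the first map that assigns all these digits. The variables $\nu_{j,z}$ are independent, and their means are bounded by a constant $\bar\nu$. The *correct table* selects these maps, and we let $\varphi$ be its function $\varphi_h$.

We claim that $|\varphi_j(u)-i|\le\lambda_j$ whenever $u$ is near $i$. This holds for $j=0$. If it holds for $j$, then the part of $u$ is relevant for the slot $(j,\varphi_j(u))$. By straightness, its index $i_0$ satisfies
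$$|i-i_0|\le(c_0\gamma_{j+1}+2r_0)/\epsilon\le\lambda_{j+1}/2.$$
So the claim holds for $j+1$. The case $j=h$ is the first assertion.

**Programs for ranges.** For a range $Y=[a,b]$, let $j(Y)$ be the least $j\le h$ with $5\lambda_j\le b-a$, and let $z(Y)$ be a multiple of $\lambda_j$ in $[a+2\lambda_j,b-2\lambda_j]$. If no such $j$ exists, let $j(Y)=h$ and $z(Y)=a$. By (11),
$$\{\varphi<a\}\subseteq\{\varphi_{j(Y)}<z(Y)\}\subseteq\{\varphi<b\}.$$

To output the middle set, a program needs the correct map only at the slots $(j,z)$ with $j<j(Y)$ and $z$ within distance $2\lambda_j$ of $Y$. Indeed, once $|\varphi_j(u)-z(Y)|>2\lambda_j$, inequality (11) decides the outcome for $u$, whatever the later maps are. There are $O(1)$ such slots for each $j$.

Now let $Y'\subseteq Y$. Then $j(Y')\ge j(Y)$, and all slots needed for $Y'$ with $j<j(Y)$ have already been set. We extend the program for $Y$ by $O(1+j(Y')-j(Y))$ moves that visit the missing slots, set each of them once, and end at $(j(Y'),z(Y'))$. The first range is handled in the same way, starting from $(0,0)$. A sequence of $g$ ranges thus needs $O(g+h)=O(\log m)$ moves.

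**Length of the programs.** There are $3^k$ pointer walks with $k$ moves. For each, the product of the $\nu_{j,z}$ over the distinct slots visited has mean at most $\bar\nu^{k+1}$. So it exceeds $(12\bar\nu)^{k+1}$ with probability at most $12^{-(k+1)}$. By a union bound over all $k$ and all walks, with probability at least $1/2$ this never happens. In that case all the programs above have length $O(\log m)$.

Finally, we make $3\lceil\log n\rceil$ independent copies of the construction, and let each program start with the index of a copy. This adds $O(\log m)$ bits, and some copy succeeds with probability at least $1-n^{-3}$. ∎

### B.2 Proof of Theorem 3.2

Let $R=q_0,\dots,q_r$. All its inner vertices lie in $U^\circ$. Divide $(0,\ell]$ into $m$ equal windows. In each window, mark the first and last index $i$ with $q_i\in\Sigma$, if there are any.

Group the marks into maximal runs in which consecutive marks differ by at most $10\tau$. Let $k-1\le2m$ be the number of runs, and let $f_p$ and $e_p$ be the first and last mark of run $p$. Then $e_p-f_p\le20m\tau$. Define
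$$z_p=\tau\lfloor f_p/\tau\rfloor,\qquad z_p^-=z_p-2\tau,\qquad z_p^+=\tau\lceil e_p/\tau\rceil+3\tau,$$
and note that $z_{p+1}^->z_p^++3\tau$.

The separation $x^p$ is specified by $z_p$, the programs for the three sets $\{\varphi<z_p^-\}$, $\{\varphi<z_p\}$ and $\{\varphi<z_p^+\}$, and a portal within distance $r_0$ of $q_{f_p}$ in $H[U]$.

By Theorem 3.1(1), the set $U\cap\{z_p^-\le\varphi<z_p^+\}$ contains the path from the portal to $q_{f_p}$. It also contains all inner vertices $q_i$ with $z_p-\tau\le i\le e_p+\tau$. These vertices are within distance $24m\tau$ of the portal inside this set, so they belong to $T_p$. Conversely, $q_i\in T_p$ implies $z_p^--\tau\le i\le z_p^++\tau$. Hence $R$ visits the trees in order.

We also have $L_p\cup T_p\subseteq U\cap\{\varphi<z_p^+\}\subseteq L_{p+1}$. So, with the initial and final separations added, we have a rule. The third assertion holds with $a_1=-\ell$ and $a_{p+1}=z_p^+$.

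Let $R_p$ be the subpath of $R$ from its last vertex in $T_{p-1}$ to its first vertex in $T_p$. Its length is at most $\min\{\ell,z_p-z_{p-1}+\tau\}$. Consider an inner vertex $q_i$ of $R_p$.

- If $p<k$, then $i<z_p-\tau$, and so $q_i\in L_p$.
- If $p>1$, then $i>e_{p-1}+\tau$, and so $q_i\notin L_{p-1}\cup T_{p-1}$.
- If $q_i\in\Sigma$, then $i$ is unmarked and lies between two marks of one window. Hence $1<p<k$ and $f_p-e_{p-1}\le\ell/m$. The length bound of the piece is then at most $\ell/m+22m\tau\le2\ell/m$, so $\Sigma$ is not removed from this piece.

Thus $R_p$ is a route of piece $p$, which proves the first assertion.

Lastly, $\hat R+\sum_p\hat R_p$ is the sum of one closed walk for each inner tree $T_p$. This walk goes from the root of $T_p$ to the first vertex of $R$ in $T_p$, follows $R$ to the last such vertex, and returns to the root. Its length is at most $48m\tau+(z_p^+-z_p^-+2\tau)\le72m\tau$. The total length is at most $144m^2\tau\le\eta\ell$. ∎

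## C Proof of Lemma 4.1

For the first assertion, let $Z$ and $Z'$ be the two components in the definition. Then $Z'\subseteq Z$. If $T'$ is adjacent to $Z'$, then $T'\subseteq Z$, and otherwise $T'$ meets no cycle of $H(L',T')$. So every cycle of $H(L',T')$ lies in $H(L,T)$.

For the second assertion, we first note that every node $(U,A,B,\ell)$ has two *escape walks*. One leads from $A$ to a vertex of $o$ and avoids $U\cup B$. The other leads from $B$ to a vertex of $o$ and avoids $U\cup A$. At the root these are subpaths of $\pi$, and the children of a branching node inherit them. For a piece, we follow solutions of the earlier or later pieces of a rule, and then the escape walk of the parent.

Let $(L,T,z)$ be an inner separation of a node $v=(U,A,B,\ell)$. A *prefix* is a path from $A$ to $T$ with inner vertices in $L$. A *suffix* is a path from $T$ to $B$ with inner vertices in $U\setminus(L\cup T)$. Let $s\in F(v)$.

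*If $s\notin F(L,T)$, then exchanging two suffixes does not change the label of $s$.* This is because the sum of the two extended suffixes is an even subset of $H(L,T)$.

*If $s\in F(L,T)$, then exchanging two prefixes does not change the label of $s$.* Let $X$ be a cycle of $H(L,T)$ separating $s$ from $o$, and suppose that the sum $X'$ of the two extended prefixes also separates them. The vertices of $X$ lie in $Z\cup T$, and those of $X'$ lie in $A\cup L\cup T$.

Since $T$ is a tree, we can walk from face $s$ to face $o$ crossing only edges that do not belong to $T$. Let $e$ be the first edge of $X\cup X'$ that we cross, and let $f$ be the face just before it. Both $X$ and $X'$ separate $f$ from $o$.

If $e\in X$, it has an endpoint in $Z$. From there, go within $Z$ to $B$, and then along the escape walk. This walk avoids all vertices of $X'$, so all faces incident with its vertices lie on one side of $X'$. These faces include $f$ and $o$, a contradiction. If $e\in X'$, start at an endpoint of $e$ outside $T$, go back along a prefix to $A$, and follow the other escape walk. This avoids all vertices of $X$, and gives the same contradiction.

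We conclude by induction from the root. The step is immediate at a branching node. Let $w=(x,x')$ be a piece of $v$, and let $s\in F(x)\setminus F(x')$. By induction, the label of $s$ is determined by the solution of $v$. Two solutions of $v$ formed using the same solution of $w$ differ only by an exchange of prefixes for $x$ and an exchange of suffixes for $x'$, where these separations are inner. Neither exchange changes the label of $s$. ∎

## D Proof of Lemma 5.1

Fix a cell $C$ of the current partition, and condition all probabilities on it. Define the positive semidefinite form
$$\langle f,g\rangle_*=\frac1{|I|}\sum_{k\in I}\mathrm{Cov}\big(\mathbf E[f\mid x_k],\mathbf E[g\mid x_k]\big).$$
By diagonalizing a rational quadratic form, we either verify the mixing condition on $C$ or find a rational $f$ with $\|f\|_*^2>c^{-2}\mathrm{Var}(f)$. In the second case, shift $f$ so that $0$ is a median.

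**Finding an event.** Put $\alpha=c^{-4}/64$. We claim that some event $\mathcal A$ of the form $\{f>s\}$ or $\{f<-s\}$, with $s\ge0$, satisfies
$$\|\mathbf 1_{\mathcal A}\|_*^2>\alpha\Pr[\mathcal A].\tag{12}$$

Suppose not. Let $g$ be the positive or negative part of $f$, and let $a(s)=\Pr[g>s]$. For $0\le s<t$, the product $\langle\mathbf 1_{g>s},\mathbf 1_{g>t}\rangle_*$ is at most $\alpha\sqrt{a(s)a(t)}$ by Cauchy–Schwarz. It is also at most $a(t)$. Taking the geometric mean of these bounds and applying the weighted AM–GM inequality, it is at most
$$\sqrt\alpha\,a(s)^{1/4}a(t)^{3/4}\le\sqrt\alpha\Big(\tfrac14(s/t)^{3/2}a(s)+\tfrac34(t/s)^{1/2}a(t)\Big).$$
We have $g=\int_0^\infty\mathbf 1_{g>s}\,ds$, as well as $\int_s^\infty(s/t)^{3/2}dt=2s$ and $\int_0^t(t/s)^{1/2}ds=2t$. Therefore
$$\|g\|_*^2\le2\sqrt\alpha\int_0^\infty2s\,a(s)\,ds=2\sqrt\alpha\,\mathbf E[g^2].$$
A median lies within one standard deviation of the mean, so $\mathbf E[f^2]\le2\mathrm{Var}(f)$. Combining the two parts of $f$ gives $\|f\|_*^2\le4\sqrt\alpha\,\mathbf E[f^2]\le c^{-2}\mathrm{Var}(f)$, a contradiction.

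We find an event satisfying (12) by trying all thresholds, and split $C$ into $\mathcal A$ and $C\setminus\mathcal A$. Both parts are non-empty, so the partition becomes mixing after fewer than $|\mathcal W|$ splits.

**The entropy of a split.** Let $a=\Pr[\mathcal A]$, and let $p$ be the random variable $\Pr[\mathcal A\mid x_k]$, with $k$ uniform in $I$. By (12), $\mathbf E[p(1-p)]\le(1-\alpha)a(1-a)$.

The binary entropy of $p$ equals $\zeta(4p(1-p))$, where
$$\zeta(z)=\frac1{\ln2}\sum_{j\ge1}\frac{1-(1-z)^j}{2j(2j-1)}$$
is increasing and concave on $[0,1]$. The function $z\zeta'(z)/\zeta(z)$ is continuous and positive on $(0,1]$, and tends to $1$ as $z\to0$. So it is bounded below by a constant $c_3>0$, and $\zeta((1-\alpha)z)\le(1-\alpha)^{c_3}\zeta(z)$. By Jensen's inequality,
$$\frac1{|I|}\sum_{k\in I}\mathrm{Ent}(\mathbf 1_{\mathcal A}\mid x_k)\le(1-\alpha)^{c_3}\,\mathrm{Ent}(\mathbf 1_{\mathcal A}).$$

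The average mutual information between $\mathbf 1_{\mathcal A}$ and $x_k$ is thus at least a constant fraction of $\mathrm{Ent}(\mathbf 1_{\mathcal A})$. In other words, each split decreases $\frac1{|I|}\sum_{k\in I}\mathrm{Ent}(x_k\mid\mathcal H)$ by at least a constant fraction of the amount by which it increases $\mathrm{Ent}(\mathcal H)$. Summing over all splits proves the lemma. ∎
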